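\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\CC}{\mathbb C}
\newcommand{\DD}{\mathbb D}
\newcommand{\PP}{\mathbb P}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\fm}{\mathfrak m}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cU}{\mathcal U}
\newcommand{\Mod}{\operatorname{\mathsf{Mod}}}
\newcommand{\Proj}{\operatorname{\mathsf{Proj}}}
\newcommand{\Tails}{\operatorname{\mathsf{Tails}}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\GKdim}{GKdim}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
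\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{example}[lemma]{Example}
\numberwithin{equation}{section}

\begin{document}

\title{Points and curves on integral non-commutative surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A non-commutative projective surface is an integral space $X=\Proj A$,
where $A$ is a graded domain of Gelfand--Kirillov dimension three with the
usual homological properties. Nothing in this definition provides a point
of $X$. We prove that if the canonical class of $X$ has non-zero degree,
then $X$ has infinitely many points, and either its function field is
finite over its center or $X$ contains a commutative curve.
The surface may be singular. We do not assume that $A$ has a normal element
or that it is a deformation of a commutative ring.
\end{abstract}

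\maketitle

\section{Introduction}

Let $A$ be a connected graded noetherian domain generated in degree one.
Smith showed that $X=\Proj A$ is an integral non-commutative space, and
that its function field $k(X)$ is the degree zero part of the graded ring
of fractions of $A$ \cite[Theorem 4.5]{Sm}. The central problem about these
function fields is Artin's conjecture \cite{Ar}, \cite{SV}. It predicts
that when $X$ is a surface, $k(X)$ is either finite over its center, or a
skew rational function field over a curve, or the function field of a
Sklyanin plane. See \cite{CN} for a recent test of it.

The known geometry of non-commutative surfaces starts from their points.
The non-commutative planes were classified through their point modules
\cite{ATV}. The blowing up and down in \cite{VdB2} and \cite{RSS} takes
place along a commutative curve that is assumed to lie on the surface.
Van den Bergh explains in the introduction to \cite{VdB2} why a smooth
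surface is expected to contain such a curve. To our knowledge, however,
it has not been shown that a surface has even one point. The affine
analogue is false, since the Weyl algebra has no non-zero finite
dimensional module.

This paper proves that the points and the curve exist. We work over $\CC$
with the surfaces of Definition \ref{defn.surface}. The Hilbert polynomial
of such a surface has the form $\frac12(dm^2+em)+c$. For a commutative
surface polarized by $H$ one has $d=H^2$ and $e=-K\cdot H$. A {\sf point}
of $X$ is a simple $X$-module whose Hilbert polynomial is a constant,
called its {\sf multiplicity}. Thus fat points are allowed.

\begin{theorem}
\label{thm.main}
Let $X=\Proj A$ be a surface with $e\ne0$. Then $X$ has infinitely many
points of some fixed multiplicity. Furthermore, at least one of the
following holds:
\begin{enumerate}
\item $k(X)$ is finite dimensional over its center;
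\item $A$ has a graded prime ideal $\mathfrak p$ with
$\GKdim A/\mathfrak p=2$.
\end{enumerate}
\end{theorem}

In the second case, by Artin and Stafford \cite{AS}, the closed subspace
$\Proj A/\mathfrak p$ is a commutative curve, possibly carrying a sheaf of
orders. So for $e\ne0$ the theorem reduces Artin's conjecture to surfaces
that contain a commutative curve.

The closest earlier results go from points to structure. Rogalski and Zhang
\cite{RZ} use point modules to map a strongly noetherian algebra to a
twisted homogeneous coordinate ring. Reichstein, Rogalski, and Zhang
\cite{RRZ} describe projectively simple rings under the hypothesis that a
point module exists. Corollary \ref{cor.simple} needs no such hypothesis.

The proof is by contradiction. Section three shows that if $X$ has few
points, then some hypersurface module $M=\cO_X/a\cO_X$ is simple and has no
extensions with any point. Section four places $M$ in a complete family of
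modules $N$, and studies a Chern number of $\RHom(M,N(m))$. This number is a
polynomial in $m$. It vanishes for all but two integers $m$, but it is
positive at $m=0$. Section five passes from points to curves.

We do not prove Artin's conjecture itself, and we do not treat the case
$e=0$. The remark ending section four says where that case escapes us.

\medskip

{\bf Sources of the method.}
In commutative geometry, the diagonal of a moduli space of sheaves was
expressed as a Chern class of an Ext complex by Ellingsrud and Str\o mme
\cite{ES} and by Markman \cite{Ma}. Twisting such a complex by a line bundle
is the idea behind the operators of Carlsson and Okounkov \cite{CO}.
That a general hypersurface module can be simple was found for Weyl algebras
by Stafford \cite{St} and by Bernstein and Lunts \cite{BL}.
The Hilbert schemes we use are those of Artin and Zhang \cite{AZ2}.

\section{Preliminaries}

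Throughout, $A$ is a connected graded $\CC$-algebra that is a domain
generated in degree one, and $\fm=A_{\ge1}$. Modules are graded right modules
unless we say otherwise. The space $X=\Proj A$ is defined by
$\Mod X=\Tails A$. We use the same letter for an $A$-module and its image
in $\Mod X$, except that the image of $A$ is $\cO$. All $X$-modules are
noetherian. We write $H^i(N)=\Ext^i_X(\cO,N)$, with dimension $h^i(N)$, and
$$
\Gamma_*N=\bigoplus_{m\in\ZZ}H^0(N(m)),\qquad N^{(i)}=H^i_\fm(N)^*,
$$
where $*$ is the graded dual. Thus $N^{(i)}$ is a left module.

\begin{definition}
\label{defn.surface}
We call $X$ a {\sf surface} if the following hold on both the left and the
right, for every finitely generated module $N$.
\begin{enumerate}
\item[(S1)] $A\otimes R$ is noetherian for every commutative noetherian
$\CC$-algebra $R$.
\item[(S2)] $A$ has a balanced dualizing complex, $N^{(i)}=0$ for
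$i>\GKdim N$, and $\GKdim N^{(i)}\le i$ for all $i$.
\item[(S3)] The function $m\mapsto\sum_i(-1)^ih^i(N(m))$ is a polynomial on
$\ZZ$, the {\sf Hilbert polynomial} of $N$. For $N=A$ it has degree two, and
we write it as $\frac12(dm^2+em)+c$.
\item[(S4)] $H^1(\cO(m))=0$ for $m\ll0$.
\end{enumerate}
\end{definition}

These are analogues of basic properties of a projective Cohen--Macaulay
surface. Condition (S1) says that $A$ is strongly noetherian. Condition (S2)
holds when the dualizing complex is Auslander and Macaulay for
GK-dimension \cite{YZ}. None of the conditions concerns global dimension or
ideals. For the rest of the paper $X$ is a surface.

We use the following published results.

\smallskip

{\bf Duality} \cite{VdB1}. The functor $\DD=R\Gamma_\fm(-)^*$ is a duality
between the bounded derived categories of finitely generated right and left
modules, and $H^{-i}(\DD N)=N^{(i)}$. It preserves finite dimensional
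modules, so it induces a duality between the bounded derived categories of
$X$ and $X^{op}=\Proj A^{op}$. Also,
$R\Gamma_\fm(N)\cong N\otimes^L_AR\Gamma_\fm(A)$.

\smallskip

{\bf Finiteness} \cite[Section 7]{AZ1}. Let $N$ and $N'$ be finitely
generated. Then $H^i_\fm(N)_m=0$ for $m\gg0$, and
$H^i(N(m))=H^{i+1}_\fm(N)_m$ for $i\ge1$. The group $\Ext^i_X(N,N')$ is finite
dimensional and equals $\Ext^i_{\Gr A}(N_{\ge j},N'_{\ge j})$ for $j\gg0$.
For $m\gg0$, $\Ext^i_X(N,N'(m))=\Ext^i_{\Gr A}(N,N'(m))$.

\smallskip

{\bf Hilbert schemes} \cite{AZ2}. The quotients of a finitely generated
module $F$ having a given Hilbert function $P$ are parametrized by a projective
scheme $\Hilb(F,P)$. The usual deformation theory of quotients applies. At
$N=F/I$ the tangent space is $\Hom_{\Gr A}(I,N)$, and obstructions lie in
$\Ext^1_{\Gr A}(I,N)$. The same obstruction space serves when $F$ varies in a
flat family.

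\smallskip

{\bf Generic flatness} \cite[Theorem 0.1]{ASZ}. If $R$ is a finitely generated
commutative $\CC$-algebra that is a domain, then a finitely generated
$A\otimes R$-module becomes flat over $R$ after inverting one non-zero
element of $R$.

\smallskip

The {\sf dimension} of an $X$-module is the degree of its Hilbert polynomial.
If the dimension is one, the leading coefficient is a positive integer called
the {\sf degree}. If the dimension is zero, the Hilbert polynomial is the
{\sf multiplicity}. We regard the zero module as $0$-dimensional.
A $0$-dimensional module $Z$ has finite length, and by (S2) it has no higher
cohomology. So $h^0(Z(m))$ is its multiplicity for every $m$. For a point $p$
we abbreviate $H^0(p(m))$ to $p_m$. The functor $Z\mapsto Z^{(1)}$ is a duality
between $0$-dimensional modules on $X$ and on $X^{op}$, and it preserves
multiplicity.

The ring $\Gamma_*\cO$ lies in the graded ring of fractions of $A$. Hence
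$H^0(\cO)$ is a finite dimensional domain, so it equals $\CC$. It follows that
$H^0(\cO(-m))=0$ for $m>0$, since a non-zero element would embed $A_m$ in $\CC$.

\begin{lemma}
\label{lem.dual}
Let $N$ have dimension at most one and Hilbert polynomial $Q$. Let $\ell$ be
the multiplicity of the $0$-dimensional module $N^{(1)}$. Then
\begin{enumerate}
\item $N^{(2)}$ has no non-zero submodule of GK-dimension at most one;
\item $h^0(N(-m))=\ell$ for $m\gg0$, and $N^{(2)}$ has Hilbert polynomial
$\ell-Q(-m)$;
\item $N$ has a $0$-dimensional $X$-submodule of multiplicity $\ell$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) If $\GKdim Z\le1$, then
$\Hom(Z,N^{(2)})=\Hom(Z[2],\DD N)=\Hom(N,(\DD Z)[-2])$. This is zero because
$(\DD Z)[-2]$ has cohomology only in positive degrees.

(2) For $m\gg0$ we have $\dim N^{(1)}_m=h^0(N(-m))$ and
$\dim N^{(2)}_m=h^1(N(-m))$.

(3) On $X^{op}$ there is a triangle
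\begin{equation}
\label{eq.triangle}
N^{(2)}[2]\to\DD N\to N^{(1)}[1]\to N^{(2)}[3].
\end{equation}
Applying $\DD$ gives a map $(N^{(1)})^{(1)}\to N$ with cone $\DD(N^{(2)}[2])$.
By (S2) the cone has no cohomology in negative degrees, so the map is monic.
\end{proof}

\begin{lemma}
\label{lem.density}
\begin{enumerate}
\item A module of dimension one has only finitely many non-isomorphic simple
quotients of dimension one.
\item If $C_1,\dots,C_s$ are non-isomorphic simple $X$-modules, then for
$n\gg0$ the map $A_n\to\bigoplus_i\Hom_\CC(H^0(C_i),H^0(C_i(n)))$ is surjective.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) The direct sum of non-isomorphic simple quotients is a quotient, and its
degree is bounded.

(2) Since $\End C_i=\CC$, bases of the spaces $H^0(C_i)$ define an epimorphism
$\cO\to\bigoplus_iC_i^{\,h^0(C_i)}$. It is surjective on sections after a large
twist.
\end{proof}

\section{Surfaces with few points}
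\label{sect.few}

Throughout this section we assume that
\begin{equation}
\tag{F}
\text{$X$ has only finitely many points of each multiplicity.}
\end{equation}
By duality the same is true of $X^{op}$, so every result below also holds on
the left. By (F) there are only countably many points. Twisting preserves
multiplicity, so each point $p$ is {\sf periodic}, meaning that
$p\cong p(\pi)$ for some $\pi>0$.

\begin{lemma}
\label{lem.hom}
Let $0\ne x\in A_1$ and $N=\cO/x\cO$. Then $\dim\Hom_X(N,N(m))\le d^2$ for all
$m$.
\end{lemma}
\begin{proof}
By (S4), $H^0(N(m))=0$ for $m\ll0$. So $N$ has no non-zero $0$-dimensional
submodule. Therefore $\Hom_X(N,N(m))$ embeds in the corresponding group for
the quotient category by the $0$-dimensional modules. There $N$ and $N(m)$ have
length at most $d$, which is their degree. It suffices to show that each simple
object $C$ of dimension one in the quotient category has endomorphism ring
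$\CC$.

Represent $C$ by a module with no non-zero $0$-dimensional submodule. Its
endomorphism ring is then $\varinjlim\Hom_X(C',C)$, where $C'$ runs over the
submodules with $C/C'$ of dimension zero. List the points as
$p^1,p^2,\dots$. Put $C^0=C$, and let $C^i$ be the intersection of the kernels
of all maps from $C^{i-1}$ to $p^1,\dots,p^i$. The $\Hom$ spaces are finite
dimensional, so $C/C^i$ has dimension zero. Every $C'$ contains some $C^i$,
because for large $i$ the images of the $C^i$ in $C/C'$ decrease strictly until
they vanish. So the endomorphism ring is a division algebra of countable
dimension over $\CC$, and hence equals $\CC$.
\end{proof}

Call a simple $X$-module $C$ of dimension at most one {\sf $n$-singular} if
every element of $A_n$ has a non-zero kernel on $H^0(C)$. Observe that a
non-zero $a\in A_n$ has such a kernel if and only if $C$ is a quotient of
$\cO/a\cO$.

\begin{lemma}
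\label{lem.singular}
For $n\gg0$ there are no $n$-singular modules.
\end{lemma}
\begin{proof}
We first show that there are finitely many $1$-singular modules. Fix
$0\ne x\in A_1$ and put $N=\cO/x\cO$. Every $1$-singular module is a quotient of
$N$, so finitely many have dimension one.

Suppose we are given $s$ non-isomorphic $1$-singular points. For each such $p$
the map $x:p_0\to p_1$ is not bijective. Choose $0\ne v\in p_0$ with $vx=0$, and
a non-zero functional $\xi$ on $p_1$ that kills $p_0x$. Let $m$ be large and
congruent to $1$ modulo the periods of all $s$ points. Periodicity identifies
$p_{m-1}$ with $p_0$ and $p_m$ with $p_1$. The functional $y\mapsto\xi(vy)$ on
$A_m$ then kills $xA_{m-1}+A_{m-1}x$. By Lemma \ref{lem.density}(2) these $s$
functionals are linearly independent.

Now $A_m/(xA_{m-1}+A_{m-1}x)$ is the cokernel of
$x:H^0(N(m-1))\to H^0(N(m))$, and the kernel of this map is $\Hom_X(N,N(m-1))$.
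By Lemma \ref{lem.hom}, $s\le d+d^2$. This proves the first assertion.

If $C$ is $n$-singular, then $C(i)$ is $1$-singular for some $0\le i<n$.
Otherwise a product of $n$ elements of $A_1$ would be injective on $H^0(C)$.
So $C$ belongs to the set
$$
\Sigma=\{C'(-i)\mid C'\text{ is $1$-singular},\ i\ge0,\ H^0(C'(-i))\ne0\},
$$
which does not depend on $n$. This set is finite up to isomorphism. For points
this follows from periodicity. If $C'$ is simple of dimension one, then
$H^0(C'(-i))=0$ for $i\gg0$ by Lemma \ref{lem.dual}.

Finally, each $C\in\Sigma$ has $h^0(C(n))\ge h^0(C)$ for $n\gg0$. By Lemma
\ref{lem.density}(2) it is not $n$-singular for $n\gg0$.
\end{proof}

The next result is a Bertini theorem.

\begin{proposition}
\label{prop.bertini}
There are $n>0$ and $0\ne a\in A_n$ such that $M=\cO/a\cO$ has the following
properties, and so does the $X^{op}$-module $M^l$ defined by $A/Aa$:
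\begin{enumerate}
\item $M$ is simple;
\item $\Ext^i_X(M,Z)=0=\Ext^i_X(Z,M)$ for all $i$ and all $0$-dimensional $Z$.
\end{enumerate}
\end{proposition}
\begin{proof}
Each choice below is made for $X$ and $X^{op}$ at the same time. Choose $n$ so
that $H^1(\cO(-n))=0$ and there are no $n$-singular modules. For each simple
module $C$ of dimension at most one, the elements of $A_n$ that are not injective
on $H^0(C)$ form a proper closed set.

Since $\CC$ is uncountable, some non-zero $a_1\in A_n$ is injective on $p_0$ for
every point $p$. The simple quotients of $\cO/a_1\cO$ then have dimension one, so
they are finite in number. Choose a non-zero $a_2\in A_n$ that is injective on
$H^0(C)$ for each of them.

Let $k_1\subset\CC$ be a countable algebraically closed field such that
$A=B\otimes_{k_1}\CC$ for a graded $k_1$-algebra $B$ containing $a_1$ and $a_2$.
Choose $t\in\CC$ transcendental over $k_1$ so that $a=a_1+ta_2$ is injective on
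$p_0$ for every point $p$. Only countably many $t$ are excluded. Twists of points
are points, so $a$ acts bijectively on $\Gamma_*Z$ for every $0$-dimensional $Z$.

\smallskip

(2) The last sentence gives $\Ext^i_X(M,Z)=0$. For the other vanishing we may take
$Z$ to be a point. The left $A$-module $W=\bigoplus_m\Ext^i_X(Z,\cO(m))$ is locally
finite and periodic. In high degrees it agrees with the finitely generated left
module $\bigoplus_m\Ext^i_{\Gr A}(Z,A(m))$. So it defines a $0$-dimensional
$X^{op}$-module, and $a$ acts bijectively on $W$ in high degrees. By periodicity it
does so in all degrees. The sequence $0\to\cO(-n)\to\cO\to M\to0$ now gives
$\Ext^i_X(Z,M)=0$.

\smallskip

(1) We first prove the following claim.

{\it A graded right ideal of $A$ containing $a$ and a non-zero homogeneous
$b\in B$ has finite codimension. The same holds for left ideals.}

If not, $M$ and $\cO/b\cO$ have a common simple quotient $C$. It is not a point,
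so it has dimension one. Apply the automorphisms of $\CC$ over $k_1$. They fix
$b$ and move $t$ to infinitely many values $t'$. They permute the finitely many
simple quotients of $\cO/b\cO$ of dimension one. So one such quotient $C'$ is a
quotient of $\cO/(a_1+t'a_2)\cO$ for infinitely many $t'$. Then no member of the
pencil spanned by $a_1$ and $a_2$ is injective on $H^0(C')$. This contradicts the
choice of $a_2$, and proves the claim.

Let $M'$ be the intersection of the maximal submodules of $M$. All simple quotients
of $M$ have positive degree, so $M/M'$ is semisimple. We show that $M'=0$.

Let $L$ be the kernel of $A\to\Gamma_*(M/M')$. It has infinite codimension in $A$.
It is stable under $\Aut(\CC/k_1(t))$, so it is spanned by homogeneous elements of
$B[t]$. If $M'\ne0$, there is such an element $l\in L$ of arbitrarily large degree
with $l\notin aA$.

Let $Q_B$ be the graded ring of fractions of $B$. Since $a_2$ is a unit in $Q_B$,
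division in $Q_B[t]$ gives
$$
l=ac+q,\qquad c\in Q_B[t],\quad q\in Q_B,
$$
with $c$ and $q$ homogeneous. Suppose $q\ne0$. Choose a non-zero homogeneous
$b\in B$ with $cb\in B[t]$ and $qb\in B$. Then $0\ne qb=lb-acb\in L$, contradicting
the claim.

So $l=ac$. The left ideal $\{y\in A\mid yc\in A\}$ contains $a$. It also contains a
common left denominator in $B$ for the coefficients of $c$. By the claim it contains
$A_{\ge j}$ for some $j$. So $c$ defines an element of the left local cohomology
module $H^1_\fm(A)$, which vanishes in large degrees. Hence $c\in A$ and $l\in aA$,
a contradiction.

Thus $M$ is semisimple. It is a quotient of $\cO$, so each simple summand has a
non-zero section. But $h^0(M)=1$, because $H^0(\cO)=\CC$ and $H^1(\cO(-n))=0$.
Therefore $M$ is simple. The argument for $M^l$ is symmetric.
\end{proof}

\section{The existence of points}

\begin{theorem}
\label{thm.points}
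A surface with $e\ne0$ has infinitely many points of some fixed multiplicity.
\end{theorem}

The proof occupies this section. Suppose that $e\ne0$ and that (F) holds. Fix $n$,
$a$, $M$, and $M^l$ as in Proposition \ref{prop.bertini}, and put $r=n^2d$. Both $M$
and $M^l$ have Hilbert polynomial
$$
P(u)=ndu+\tfrac12n(e-nd).
$$
It satisfies
\begin{equation}
\label{eq.P}
P(u+n)-P(u)=r,\qquad P(u)+P(n-u)=ne.
\end{equation}
For every $X$-module $N$ there is a triangle
\begin{equation}
\label{eq.rhom}
\RHom_X(M,N)\to R\Gamma(X,N)\xrightarrow{\ a\ }R\Gamma(X,N(n)).
\end{equation}
If $N$ has Hilbert polynomial $P$, it follows that $\RHom_X(M,N(m))$ has cohomology
only in degrees $0,1,2$, and has Euler characteristic $-r$.

\begin{lemma}
\label{lem.jump}
Let $N$ have Hilbert polynomial $P$, and let $m\in\ZZ$.
\begin{enumerate}
\item If $\Hom_X(M,N(m))\ne0$, then $N\cong M(-m)\oplus Z$, where $Z$ is
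$0$-dimensional of multiplicity $ndm$.
\item If $\Ext^2_X(M,N(m))\ne0$, then $N\cong N'\oplus Z$, where $Z$ is
$0$-dimensional of multiplicity $n(dm+e)$, and $\Ext^1_X(N',Z)=0$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) A non-zero map $M\to N(m)$ is monic, and its cokernel has Hilbert polynomial
$ndm$. The resulting extension splits by Proposition \ref{prop.bertini}(2).

(2) Put $L=N(m)$, and let $\ell$ be the multiplicity of $L^{(1)}$. By
\eqref{eq.rhom}, the dual of $\Ext^2_X(M,L)$ is the kernel of
$a:L^{(2)}_{-n}\to L^{(2)}_0$. A non-zero element of this kernel gives a map
$M^l\to L^{(2)}(-n)$. By Lemma \ref{lem.dual}(1) this map is non-zero on $X^{op}$,
so it is monic. By Lemma \ref{lem.dual}(2) and \eqref{eq.P}, its target has Hilbert
polynomial
$$
\ell-P(n-u)-ndm=P(u)+\ell-n(dm+e).
$$
So its cokernel is $0$-dimensional. The cokernel splits off by Proposition
\ref{prop.bertini}(2), and is therefore zero by Lemma \ref{lem.dual}(1). Hence
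$L^{(2)}\cong M^l(n)$ on $X^{op}$, and $\ell=n(dm+e)$.

It follows that $\RHom(L^{(1)},L^{(2)})=0$ on $X^{op}$. In particular the triangle
\eqref{eq.triangle} for $L$ splits. Applying $\DD$ gives $L\cong L'\oplus Z$, where
$L'=\DD(L^{(2)}[2])$ and $Z=\DD(L^{(1)}[1])$. The module $Z$ is $0$-dimensional of
multiplicity $\ell$, and
$$
\RHom_X(L',Z)=\RHom(L^{(1)}[1],L^{(2)}[2])=0.
$$
Now twist by $-m$.
\end{proof}

Take $N=M$ and $m=0$ in part (2). Since $e\ne0$ and $M$ is simple of dimension one,
we get $\Ext^2_X(M,M)=0$. Therefore
\begin{equation}
\label{eq.ext}
\End_XM=\CC,\qquad\dim\Ext^1_X(M,M)=r+1,\qquad\Ext^2_X(M,M)=0.
\end{equation}

We next place $M$ in a complete family. Choose $j$ with $H^1(M(j))=0$ and
$H^0(M(j))\ne0$. Every non-zero $s\in H^0(M(j))$ gives an epimorphism
$\cO(-j)\to M$. Fix one, with kernel $I$. The long exact sequence for
$\Hom_X(-,M)$, together with \eqref{eq.ext}, gives
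\begin{equation}
\label{eq.tangent}
\dim\Hom_X(I,M)=P(j)+r,\qquad\Ext^1_X(I,M)=0.
\end{equation}
Choose $j'$ so large that the following hold.
\begin{itemize}
\item The two groups in \eqref{eq.tangent} are computed in $\Gr A$ after truncating
at $j'$.
\item $h^0(M(m))=P(m)$ for $m\ge j'$.
\item $sA_{m-j}=H^0(M(m))$ for all $m\ge j'$ and all non-zero $s\in H^0(M(j))$.
\end{itemize}
The last condition can be met for all $s$ at once. Indeed, for large $m$ the
sections $s$ that satisfy it form an increasing sequence of open sets covering the
projective space $\PP H^0(M(j))$.

Put $F=A(-j)_{\ge j'}$, and consider $\Hilb(F,P)$, where $P$ is restricted to
$m\ge j'$. By \eqref{eq.tangent} it is smooth of dimension $P(j)+r$ at the point
defined by our epimorphism. Let $T$ be the irreducible component through that point,
with its reduced structure. Let $\cU$ be the universal quotient on $T$, and write
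$N_t$ for its fiber at $t$.

\begin{proposition}
\label{prop.family}
Let $t\in T$ and $m\in\ZZ$.
\begin{enumerate}
\item If $\Hom_X(M,N_t(m))\ne0$, then $m=0$ and $N_t\cong M$.
\item If $\Ext^2_X(M,N_t(m))\ne0$, then $m=-e/d$.
\item The set $T_0=\{t\mid N_t\cong M\text{ in }\Mod X\}$ is non-empty and has
codimension at least $r+1$ in $T$.
\end{enumerate}
\end{proposition}
\begin{proof}
By Lemma \ref{lem.jump} and Proposition \ref{prop.bertini}(2), parts (1) and (2)
follow once we exclude a decomposition $N_t\cong N'\oplus Z$ in which $Z$ is
$0$-dimensional of multiplicity $\ell>0$ and $\Ext^1_X(N',Z)=0$.

Suppose there is one. Choose $i\gg0$ so that $(N_t)_{\ge i}=N'_{\ge i}\oplus Z_{\ge i}$,
the module $Z_{\ge i}$ has constant Hilbert function $\ell$, and
$\Ext^1_{\Gr A}(N'_{\ge i},Z_{\ge i})=0$. Let $S\to T$ parametrize the quotients of
the fibers of $\cU_{\ge i}$ that have this Hilbert function. It is closed in
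$T\times\Hilb(F_{\ge i},\ell)$, so it is projective over $T$.

The obstruction space vanishes at the point of $S$ given by $Z_{\ge i}$, so $S\to T$
is smooth there. The image of $S$ is thus closed and contains a non-empty open set.
Hence it is all of $T$. In particular $M$ has a non-zero $0$-dimensional quotient,
which is false.

(3) The set $T_0$ contains our chosen point. If $t\in T_0$, then the map $F\to N_t$
defines a non-zero $s\in H^0(M(j))$, up to a scalar. By the choice of $j'$, the
image of $N_t$ in $\Gamma_*M$ already has Hilbert function $P$. So $N_t$ is the
quotient of $F$ defined by $s$. Thus $T_0$ lies in the image of $\PP H^0(M(j))$,
which has dimension $P(j)-1$.
\end{proof}

We need a version of \eqref{eq.rhom} over $T$. Let $\cQ$ be the cone of the map
$R\Gamma_\fm(A)\to A$ of complexes of bimodules. For every module $N$,
$$
(N\otimes^L_A\cQ)_m\cong R\Gamma(X,N(m)),
$$
compatibly with the right action of $A$. Put $\cR_m=(\cU\otimes^L_A\cQ)_m$.

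Locally on $T$, the sheaf $\cU$ has a resolution by finitely generated free
$\cO_T\otimes A$-modules, by (S1). The complex $\cQ$ has bounded, locally finite
cohomology. So $\cR_m$ is bounded above and has coherent cohomology. Since $\cU$ is
flat over $T$, the derived fiber of $\cR_m$ at $t$ is $R\Gamma(X,N_t(m))$, which
lives in degrees $0$ and $1$. Hence $\cR_m$ is a perfect complex on $T$.

Define $\cE_m$ by the triangle
$$
\cE_m\to\cR_m\xrightarrow{\ a\ }\cR_{m+n}.
$$
It is perfect of rank $-r$, and its derived fiber at $t$ is $\RHom_X(M,N_t(m))$. Fix
an ample class $\eta$ on $T$, and set
$$
\varphi(m)=\int_Tc_{r+1}(-[\cE_m])\cdot\eta^{P(j)-1}.
$$

\begin{lemma}
\label{lem.poly}
The function $\varphi:\ZZ\to\ZZ$ is a polynomial.
\end{lemma}
\begin{proof}
We may compute $\varphi$ after pulling everything back to a resolution of
singularities $\widetilde T\to T$. Let $\cG$ be a vector bundle on $\widetilde T$.
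Each $A$-module $W^i=H^i(\widetilde T,\cG\otimes\cU)$ is finitely generated, because
$\cG\otimes\cU$ has a resolution by finite sums of sheaves $\mathcal L\otimes A(v)$
with $\mathcal L$ invertible. The projection formula gives
$$
R\Gamma(\widetilde T,\cG\otimes\cR_m)\cong
\bigl(R\Gamma(\widetilde T,\cG\otimes\cU)\otimes^L_A\cQ\bigr)_m.
$$
Therefore
$$
\chi(\widetilde T,\cG\otimes\cR_m)=\sum_{i,q}(-1)^{i+q}h^q(W^i(m)).
$$
By (S3) this is a polynomial in $m$.

Consider the rational Chow ring of $\widetilde T$ modulo numerical equivalence. It is
finite dimensional and is spanned by the Chern characters of vector bundles. By the
Riemann--Roch theorem, the class of $\operatorname{ch}(\cR_m)$ in this ring is
therefore a polynomial function of $m$. The same holds for
$\operatorname{ch}(\cE_m)$. Chern classes are polynomials in the components of the
Chern character, so $\varphi$ is a polynomial.
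\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.points}]
Suppose $m\ne0$ and $m\ne-e/d$. By Proposition \ref{prop.family}, every fiber of
$\cE_m$ has cohomology only in degree one. So $\cE_m[1]$ is a vector bundle of rank
$r$, and $\varphi(m)=0$. By Lemma \ref{lem.poly}, $\varphi$ is identically zero.

Now take $m=0$. Since $e\ne0$, the fibers of $\cE_0$ have no cohomology in degree
two. So $\cE_0$ is represented by a map $V_0\to V_1$ of vector bundles with
$\operatorname{rank}V_1-\operatorname{rank}V_0=r$. This map fails to be injective on
the fiber at $t$ exactly when $t\in T_0$.

Every component of such a degeneracy locus has codimension at most $r+1$. By
Proposition \ref{prop.family}(3), $T_0$ is therefore non-empty of pure codimension
$r+1$. By the Thom--Porteous formula \cite[Theorem 14.4]{Fu}, the class
$c_{r+1}(V_1-V_0)\cap[T]$ is represented by a positive cycle with support $T_0$.
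Since $\eta$ is ample, $\varphi(0)>0$. This contradiction shows that (F) fails.
\end{proof}

\begin{example}
The polynomial can be seen on a non-commutative plane, where $d=1$ and $e=3$. Let $M$
be a line and let $T$ be the dual plane of all lines, so that $r=1$. The class
$-[\cE_m]$ is $(m+2)[\cO_T]-(m+1)[\cO_T(-1)]$, and its second Chern number is
$\binom{m+2}{2}$. It equals $1$ at $m=0$ and at $m=-e/d=-3$. Its non-vanishing for
$m>0$ forces non-zero maps from $M$ to twists of lines. The cokernels of these maps
are $0$-dimensional, and they supply points of the plane.
\end{example}

{\bf Remark.}
When $e=0$ the two exceptional values of $m$ coincide. Then $\Ext^2_X(M,M)$ need not
vanish, and the contributions of $\Hom$ and $\Ext^2$ to $\varphi(0)$ may cancel. This
is the only reason for the hypothesis on $e$. Sections three and five do not use it.

\section{The existence of curves}

We no longer assume (F).

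\begin{lemma}
\label{lem.uniform}
For each $\mu$ there is an integer $j\ge0$ such that $sA_j=p_j$ for every point $p$ of
multiplicity $\mu$ and every non-zero $s\in p_0$.
\end{lemma}
\begin{proof}
If not, then for each $i$ there is a pair $(p^i,s^i)$ with $s^iA_i\ne p^i_i$. Fix a
non-principal ultrafilter on the indices, and let $K$ be the corresponding ultrapower
of $\CC$. The degreewise ultraproduct of the modules $\Gamma_*p^i$ is a module over
$A\otimes K$ having dimension $\mu$ in each degree. Let $N$ be its submodule generated
by $(s^i)$.

The annihilator of this generator is finitely generated. So $N=N_R\otimes_RK$, where
$R\subset K$ is a finitely generated $\CC$-algebra and $N_R$ is a cyclic
$A\otimes R$-module. By generic flatness we may assume that $N_R$ is flat over $R$.

For almost all $i$, taking $i$-th coordinates defines a homomorphism $R\to\CC$. The
corresponding specialization $N^i$ of $N_R$ maps onto $s^iA$. It has the same Hilbert
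function as $N$, which is at most $\mu$. Since $p^i$ is simple, $s^iA$ has multiplicity
$\mu$. Hence $\dim_KN_j=\mu$ for $j\gg0$, and the kernel of $N^i\to s^iA$ is finite
dimensional.

By flatness, a resolution of $N_R$ by finitely generated free modules specializes to a
free resolution $F_\bullet$ of $N^i$, whose terms do not depend on $i$. The functor
$H^q_\fm$ vanishes for $q>3$. So $H^0_\fm(N^i)_j=0$ as soon as $H^q_\fm(F_q)_j=0$ for
$0\le q\le3$. Consequently there is a single $j_0$ such that $\dim s^iA_j=\mu$ for all
$j\ge j_0$ and almost all $i$. Taking $j=i\ge j_0$ gives a contradiction.
\end{proof}

\begin{theorem}
\label{thm.curves}
Suppose that a surface $X$ has infinitely many points of multiplicity $\mu$. Then either
$k(X)$ is finite dimensional over its center, or $A$ has a graded prime ideal
$\mathfrak p$ with $\GKdim A/\mathfrak p=2$.
\end{theorem}
\begin{proof}
Let $\cP$ be the set of isomorphism classes of points of multiplicity $\mu$. It is
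stable under twisting. For a non-zero homogeneous $b\in A$, put
$$
V(b)=\{p\in\cP\mid b\text{ is not injective on }p_0\}.
$$
Then $V(b)\subset V(bc)$ for all non-zero homogeneous $c$. By the Ore condition, any
finite union of the sets $V(b)$ is contained in a single one.

Suppose first that $V(b)\ne\cP$ for every $b$. Then some ultrafilter on $\cP$ contains
the complement of every $V(b)$. Let $W$ be the degreewise ultraproduct of the modules
$\Gamma_*p$. Each $W_m$ has dimension $\mu$ over a field $K$, and every non-zero
homogeneous element of $A$ is injective on $W_0$. By counting dimensions, every such
element is bijective on $W_0$, and hence on $W_m$ for all $m\ge0$.

So $k(X)$ acts $K$-linearly on $W_0$. The element $ab^{-1}$ sends $v$ to the unique $w$
with $wb=va$. This embeds $k(X)$ in the ring of $\mu\times\mu$ matrices over $K$. By
Kaplansky's theorem, $k(X)$ is finite dimensional over its center.

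Suppose instead that $V(b)=\cP$ for some $b$. Take $j$ as in Lemma \ref{lem.uniform}.
The map
$$
A_m\to\Hom_\CC\bigl(A_j,(A/bA)_{j+m}\bigr)
$$
given by right multiplication has a source of quadratic growth and a target of linear
growth. So there is a non-zero homogeneous $x$ with $A_jx\subset bA$.

Each $p\in\cP$ has a non-zero $s\in p_0$ with $sb=0$. Hence $p_jx=sA_jx\subset sbA=0$.
Since $\cP$ is stable under twisting, $x$ annihilates $\Gamma_*p$ for every $p\in\cP$.

The common annihilator $J$ of these modules is thus a non-zero graded ideal, so
$\GKdim A/J\le2$. Every $p\in\cP$ is a quotient of the $X$-module $A/J$. Since $\cP$ is
infinite, $A/J$ is not $0$-dimensional. Hence $\GKdim A/J=2$. Some product of the primes
minimal over $J$ lies in $J$, and these primes are graded. So one of them has a quotient
ring of GK-dimension two.
\end{proof}

Theorems \ref{thm.points} and \ref{thm.curves} together prove Theorem \ref{thm.main}.
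Recall that $A$ is {\sf projectively simple} if every non-zero graded ideal has finite
codimension \cite{RRZ}.

\begin{corollary}
\label{cor.simple}
Let $X=\Proj A$ be a surface with $e\ne0$. Suppose that $A$ has no graded prime factor
ring of GK-dimension two; this holds, for example, if $A$ is projectively simple. Then
$k(X)$ is finite dimensional over its center.
\end{corollary}

\begin{thebibliography}{VdB2}

\bibitem[Ar]{Ar}
M. Artin, Some problems on three-dimensional graded domains, in
{\it Representation theory and algebraic geometry}, London Math. Soc. Lecture Note
Ser. 238, Cambridge Univ. Press, 1997, 1--19.

\bibitem[ASZ]{ASZ}
M. Artin, L. W. Small, and J. J. Zhang, Generic flatness for strongly Noetherian
algebras, {\it J. Algebra} {\bf 221} (1999), 579--610.

\bibitem[AS]{AS}
M. Artin and J. T. Stafford, Semiprime graded algebras of dimension two,
{\it J. Algebra} {\bf 227} (2000), 68--123.

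\bibitem[ATV]{ATV}
M. Artin, J. Tate, and M. Van den Bergh, Some algebras associated to automorphisms of
elliptic curves, in {\it The Grothendieck Festschrift I}, Birkh\"auser, 1990, 33--85.

\bibitem[AZ1]{AZ1}
M. Artin and J. J. Zhang, Noncommutative projective schemes, {\it Adv. Math.}
{\bf 109} (1994), 228--287.

\bibitem[AZ2]{AZ2}
M. Artin and J. J. Zhang, Abstract Hilbert schemes, {\it Algebr. Represent. Theory}
{\bf 4} (2001), 305--394.

\bibitem[BL]{BL}
J. Bernstein and V. Lunts, On non-holonomic irreducible $D$-modules,
{\it Invent. Math.} {\bf 94} (1988), 223--243.

\bibitem[CO]{CO}
E. Carlsson and A. Okounkov, Exts and vertex operators, {\it Duke Math. J.}
{\bf 161} (2012), 1797--1815.

\bibitem[CN]{CN}
D. Chan and A. Nyman, Three-periodic helices on elliptic curves and their associated
regular algebras, arXiv:2604.21900.

\bibitem[ES]{ES}
G. Ellingsrud and S. A. Str\o mme, Towards the Chow ring of the Hilbert scheme of
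$\PP^2$, {\it J. Reine Angew. Math.} {\bf 441} (1993), 33--44.

\bibitem[Fu]{Fu}
W. Fulton, {\it Intersection theory}, 2nd ed., Springer, 1998.

\bibitem[Ma]{Ma}
E. Markman, Generators of the cohomology ring of moduli spaces of sheaves on symplectic
surfaces, {\it J. Reine Angew. Math.} {\bf 544} (2002), 61--82.

\bibitem[RRZ]{RRZ}
Z. Reichstein, D. Rogalski, and J. J. Zhang, Projectively simple rings,
{\it Adv. Math.} {\bf 203} (2006), 365--407.

\bibitem[RSS]{RSS}
D. Rogalski, S. J. Sierra, and J. T. Stafford, Ring-theoretic blowing down: I,
arXiv:1603.08128.

\bibitem[RZ]{RZ}
D. Rogalski and J. J. Zhang, Canonical maps to twisted rings, {\it Math. Z.}
{\bf 259} (2008), 433--455.

\bibitem[Sm]{Sm}
S. P. Smith, Integral non-commutative spaces, {\it J. Algebra} {\bf 246} (2001),
793--810.

\bibitem[St]{St}
J. T. Stafford, Non-holonomic modules over Weyl algebras and enveloping algebras,
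{\it Invent. Math.} {\bf 79} (1985), 619--638.

\bibitem[SV]{SV}
J. T. Stafford and M. Van den Bergh, Noncommutative curves and noncommutative surfaces,
{\it Bull. Amer. Math. Soc.} {\bf 38} (2001), 171--216.

\bibitem[VdB1]{VdB1}
M. Van den Bergh, Existence theorems for dualizing complexes over non-commutative graded
and filtered rings, {\it J. Algebra} {\bf 195} (1997), 662--679.

\bibitem[VdB2]{VdB2}
M. Van den Bergh, Blowing up of non-commutative smooth surfaces,
{\it Mem. Amer. Math. Soc.} {\bf 154} (2001), no. 734.

\bibitem[YZ]{YZ}
A. Yekutieli and J. J. Zhang, Rings with Auslander dualizing complexes,
{\it J. Algebra} {\bf 213} (1999), 1--51.

\end{thebibliography}

\end{document}
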